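\documentclass{amsart}

\usepackage{amsthm,amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{mthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The ADHM equations have no general rational solution}
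\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the variety of ADHM data of rank 2 instantons of charge $n$ on $\PP^3$ is not unirational, and not even rationally connected, when $n$ is even and sufficiently large. The proof rests on a study of the boundary of the instanton moduli space. For every large $n$, we construct exponentially many non-uniruled boundary divisors on its quotient by $PGL_4$, lying over rank 0 instanton sheaves supported on grids of lines. It also follows that a unirational parametrization of the moduli space itself would have degree at least exponential in $n$.
\end{abstract}

\maketitle

\section{Introduction}

In 1978, Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM} reduced the construction of $SU(2)$ instantons on $S^4$ to a system of quadratic equations. In complex form, an \emph{ADHM datum of charge $n$} consists of two symmetric $n\times n$ matrices $A$, $B$ and an $n\times2$ matrix $I$ with rows $I_1,\dots,I_n$, whose entries are polynomials of degree at most one in a variable $\zeta$, such that
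\begin{equation}\label{adhm}
[A,B]+(I_i\wedge I_j)_{i,j}=0 .
\end{equation}
A nondegenerate datum defines a monad
\[
0\to n\cdot\calo_{\PP^3}(-1)\to(2n+2)\cdot\calo_{\PP^3}\to n\cdot\calo_{\PP^3}(1)\to0
\]
whose cohomology is a rank 2 instanton bundle. Let $\cala(n)$ be the irreducible component of the solutions of (\ref{adhm}) that contains the data of the instantons on $S^4$. Let $\calx(n)$ be the corresponding component, of dimension $8n-3$, of the moduli space $\cali(n)$ of instanton bundles. We deal only with these components, and do not use the irreducibility and smoothness statements of \cite{T1,T2,JV}.

The ADHM construction left open the problem of actually solving (\ref{adhm}), that is, of writing the general instanton by means of matrices that depend rationally on free parameters. The classical solutions \cite{CWS,KS} stop at $n=3$; see \cite{DKM} for the role of the problem in physics. Its counterpart in algebraic geometry is the rationality problem for $\cali(n)$. Rationality was proved for $n=2,3,5$ in \cite{Ha,ES,Ka}, and arguments for arbitrary charge have been proposed in the preprints \cite{MT,HT}; on the latter, see Remark \ref{degree} below.

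We show that no general solution exists.

\begin{mthm}\label{mthm1}
For every sufficiently large even $n$, the variety $\cala(n)$ dominates a non-uniruled variety of dimension $8n-14$. In particular, $\cala(n)$ is neither unirational nor rationally connected, and no family of solutions of (\ref{adhm}) depending rationally on free parameters contains the general instanton of charge $n$.
\end{mthm}

The obstruction comes from the boundary of the moduli space. Jardim, Markushevich and Tikhomirov \cite{JMT} found boundary divisors made of instanton sheaves singular along rational curves. Jardim, Maican and Tikhomirov \cite{JMaT} determined all components of the moduli of instanton sheaves of ranks 2 and 0 up to charge 4, and showed how to smooth instanton sheaves singular along skew lines. Here we degenerate instead to configurations of $n$ lines with a very large number of triple points. By the \emph{degree} of a curve in $\calx(n)$ we mean its degree with respect to the map that sends a bundle to its divisor of jumping lines.

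\begin{mthm}\label{mthm2}
There is $\varepsilon>0$ such that the following hold for every sufficiently large $n$.
\begin{itemize}
\item[(i)] A suitable smooth projective model of $\calx(n)/PGL_4$ has at least $2^{\varepsilon n}$ boundary divisors that are not uniruled.
\item[(ii)] Every rational curve through a very general point of $\calx(n)$, other than the curves contained in a $PGL_4$-orbit, has degree at least $2^{\varepsilon n}$.
\item[(iii)] If a family of monads, with entries polynomial of degree at most $d$ in free parameters, contains the general member of $\calx(n)$, then $d\ge2^{\varepsilon n}$.
\end{itemize}
\end{mthm}

We do not decide whether $\calx(n)$ itself is unirational. The variety $\cala(n)$ dominates a double cover of $\calx(n)$, and for even $n$ this cover is what turns the estimate (ii) into Main Theorem \ref{mthm1}. The lower bound on $n$ is not made explicit.

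The divisors are constructed in Section \ref{divisors}. In Section \ref{rigidity} we prove that they are not uniruled, using the fibered power theorem of Abramovich \cite{Ab}, which goes back to Caporaso, Harris and Mazur \cite{CHM}. Main Theorems \ref{mthm2} and \ref{mthm1} are proved in Sections \ref{moduli} and \ref{final}, respectively.

We work over $\C$. Varieties are usually considered up to birational equivalence, and quotients are defined by fields of invariants. We use freely the facts on free rational curves and on the maximal rationally connected (MRC) fibration in \cite{Ko}. Recall that the base of the MRC fibration is not uniruled \cite{GHS}.

\section{ADHM data and jumping lines}\label{data}

Let $X_0,\dots,X_3$ be coordinates on $\PP^3$ dual to a basis $e_0,\dots,e_3$, let $\zeta=X_1/X_0$, and let $\GG$ be the Grassmannian of lines. Denote by $\LL$ the 4-dimensional space of maps $\C\to\C^2$ of degree at most one. The lines disjoint from $\{X_0=X_1=0\}$ are the graphs of the elements $y=y^0+\zeta v$ of $\LL$. Any $n$ such lines $\ell_1,\dots,\ell_n$ define a \emph{diagonal datum}, with $(A_{ii},B_{ii})=y_i$ and $I=0$.

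We use the familiar Calogero--Moser coordinates at $\zeta=0$ and $\zeta=\infty$. Take $(y_i,I_i)_i$ in $\LL^{2n}$, with $I_i=I_i^0+\zeta I_i^1$, such that the first coordinates of the $y^0_i$ are distinct, and likewise for the $v_i$. Define a diagonal matrix $A^0$ and a symmetric matrix $B^0$ by
\[
(A^0_{ii},B^0_{ii})=y_i^0,\qquad B^0_{ij}=-\frac{I^0_i\wedge I^0_j}{A^0_{ii}-A^0_{jj}}\quad(i\ne j).
\]
Define $A^1,B^1$ in the same way from $v_i$ and $I_i^1$. For $g\in O_n$, the triple
\[
(A^0+\zeta gA^1g^{-1},\ B^0+\zeta gB^1g^{-1},\ I^0+\zeta gI^1)
\]
satisfies the constant and the quadratic part of (\ref{adhm}). Let $\mu(y,I,g)$ be the coefficient of $\zeta$, and let $\calf$ be the scheme $\{\mu=0\}$. By conjugation, $O_n\times\calf$ is an \'etale Galois cover of the scheme of ADHM data for which both coefficients of $A$ have simple spectrum. Its group is $W\times W$, where $W$ is the group of signed permutations, and $(w_0,w_1)$ sends $g$ to $w_0gw_1^{-1}$.

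Write $g=(1+U/2)(1-U/2)^{-1}$ with $U$ skew-symmetric. Put $y_{ij}=y_i-y_j=y^0_{ij}+\zeta v_{ij}$, and let $p=p_{ij}$ be the zero of the first coordinate of $y_{ij}$. Up to terms of order three in $(U,I)$, a direct expansion gives
\begin{equation}\label{expansion}
\mu_{ij}=-U_{ij}\;y^0_{ij}\wedge v_{ij}+\frac12\sum_kU_{ik}U_{kj}\;y^0_{ij}\wedge(v_i+v_j-2v_k)+\frac{I_i(p)\wedge I_j(p)}{p}.
\end{equation}
The coefficient $y^0_{ij}\wedge v_{ij}$ vanishes exactly when $\ell_i$ meets $\ell_j$. Hence $\calf\to\LL^{2n}$ is \'etale at $(y,0,1)$ when the lines are skew, and a general diagonal datum lies on a unique component of the ADHM scheme. This component is $O_n$-invariant, and it is $\cala(n)$. Indeed, the data of the instantons on $S^4$ are smooth points of the ADHM scheme, they form a connected set modulo the orthogonal group \cite{Do}, and the 't Hooft data among them converge to general diagonal data.

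The monad of an ADHM datum is given by the $n\times(2n+2)$ matrix of linear forms
\[
\beta=(X_0A-X_2,\ X_0B-X_3,\ X_0I),
\]
and (\ref{adhm}) says that $\beta J\beta^T=0$ for a fixed symplectic matrix $J$. For a diagonal datum, the cokernel of $\beta$ is the rank 0 instanton sheaf $\bigoplus\calo_{\ell_i}(1)$. For any matrix of linear forms with $\beta J\beta^T=0$, the formula $\phi_\beta(e\wedge e')=\beta(e)J\beta(e')^T$ defines a linear map from $\Lambda^2\C^4$ to symmetric matrices. Its determinant
\[
\Delta_\beta\in H^0(\GG,\calo(n))
\]
is the equation of the jumping lines. An ADHM datum has $\phi_\beta(e_2\wedge e_3)=1$. For a diagonal datum, $\Delta_\beta$ is the product of the equations of the tangent hyperplanes to $\GG$ at $\ell_1,\dots,\ell_n$.

Let $\caln(n)$ be the closure of $(GL_n\times Sp_{2n+2})\cdot\cala(n)$. By Witt's theorem, its open subset where $\Delta_\beta(e_2\wedge e_3)\ne0$ is
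\begin{equation}\label{bundle}
(GL_n\times Sp_{2n+2})\times^{O_n\times SL_2}\cala(n).
\end{equation}
The same description applies to all solutions of $\beta J\beta^T=0$. So $\caln(n)$ is a component of the set of these solutions, and is therefore $GL_4$-invariant. Birationally,
\[
\calx(n)=\caln(n)/(GL_n\times Sp_{2n+2})=\cala(n)/(O_n\times SL_2).
\]

\begin{lemma}\label{general}
Let $n\ge2$, and let $\beta\in\cala(n)$ be general.
\begin{itemize}
\item[(i)] The pair $(\GG,\frac12\{\Delta_\beta=0\})$ is klt.
\item[(ii)] The restriction of $\Delta_\beta$ to the plane of lines through $e_3$ is not a product of linear forms.
\item[(iii)] The stabilizer of $\beta$ in $GL_n\times Sp_{2n+2}$ is $\{\pm(1,1)\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (i) is open. It holds for a general diagonal datum, whose divisor has only normal crossings and ordinary double points.

Property (ii) is also open, and the restriction in question is $\det(X_2-X_0A)$. Take $I_1,I_2$ small and general, and $I_i=0$ for $i\ge3$. The solution $g$ near $1$ is block diagonal, with $U_{12}\ne0$ by (\ref{expansion}), and the first $2\times2$ block contributes a smooth conic.

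For (iii), the stabilizer lies in $O_n\times SL_2$. An orthogonal matrix commuting with $A^0$ and $B^0$ is $\pm1$, since $A^0$ has simple spectrum and no entry of $B^0$ vanishes. The $SL_2$ component is then determined by $I$.
\end{proof}

\section{Boundary divisors attached to grids of lines}\label{divisors}

\subsection{Grids}

A \emph{pattern} is a finite graph $\Gamma$ whose vertices have three colours, with no edge between vertices of the same colour. We denote vertices of the three colours by the letters $a$, $b$, $c$. The pattern is \emph{full} if it is complete tripartite, with at least $s_0:=1000$ vertices of each colour. To \emph{add a layer} is to add one vertex and join it to at least $s_0$ vertices of each of the other two colours, chosen so that all edges between these two sets are already present. A pattern is \emph{admissible} if it is obtained from a full one by adding layers.

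Let $f:(\PP^1)^3\to\PP^3$ be given by four general trilinear forms, and place the vertices of the three colours at general points of the three factors. The edge $ab$ determines the line $f(\{a\}\times\{b\}\times\PP^1)$, which we also call $ab$, and similarly for the other edges. If $\Gamma$ has $n$ edges, let $\cals_\Gamma\subset\GG^n$ be the irreducible variety of the labelled configurations so obtained.

Since $f$ is a general projection of the Segre threefold, two lines meet only if they meet in $(\PP^1)^3$. Thus the lines at a given vertex lie in the two rulings of a smooth quadric, and the only triples of pairwise meeting lines are the triangles $ab,ac,bc$ of $\Gamma$. Such a triple is concurrent and not coplanar; as in incidence geometry, we call it a \emph{joint}.

\begin{lemma}\label{grids}
Let $\Gamma$ be admissible, and take a general configuration in $\cals_\Gamma$.
\begin{itemize}
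\item[(i)] The incidence relation among its lines determines the graph $\Gamma$.
\item[(ii)] It determines $f$ and the positions of the vertices, up to $(PGL_2)^3$.
\item[(iii)] If $\Gamma$ is full, every first order deformation of the lines that preserves all incidences is tangent to $\cals_\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Two skew lines of the configuration have two common transversals in it only if they are of the form $ab,ab'$, up to a permutation of the colours. In that case all such transversals are of the form $ac$. So the vertices of $\Gamma$ correspond to the maximal induced complete bipartite subgraphs of the incidence graph with at least two elements on each side. This gives (i).

The cross-ratios of the joints on the lines determine the vertices. If $f$ and $f'$ agree at all joints, the forms $f\wedge f'$ of tridegree $(2,2,2)$ vanish on a large product set, hence identically. This gives (ii).

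For (iii), work over $\C[\epsilon]/(\epsilon^2)$. The three lines of a joint remain concurrent, and the lines at a vertex remain on the quadric spanned by three of them. Hence the cross-ratios of the joints on the line $ab$ depend neither on $a$ nor on $b$, and similarly for the other colours. Fix two vertices $a_1,a_2$. Their deformed quadrics, with their joints, are then the images of one deformed grid in $\PP^1\times\PP^1$ under two bilinear maps, and these interpolate to a trilinear map. Subtracting the corresponding tangent vector to $\cals_\Gamma$, we may assume that the lines at $a_1$ and $a_2$ do not move. Then the lines $bc$ do not move, nor do the quadrics of the vertices $b$ and $c$. The joint $abc$ slides along $bc$ by a variation of its coordinate $a$. This variation is independent of $c$, because $ab$ stays on the quadric of $b$; likewise it is independent of $b$. So the deformation comes from moving the vertices $a$.
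\end{proof}

\subsection{The cover attached to a joint}

A \emph{decoration} of a line $\ell_i$ is a pair $z_i=(\nu_i,\iota_i)\in\LL^2$. Consider a joint $\ell_1,\ell_2,\ell_3$ lying over $\zeta=p$. The number $\rho=(v_1-v_3)\wedge(v_2-v_3)$ is nonzero. Put
\[
x_{ij}=\nu_i(p)\wedge(v_i-v_j)/\rho,\qquad\eta_i=\iota_i(p)/\sqrt\rho .
\]
Then $w_i=(x_{ij},x_{ik},\eta_i)\in\C^4$ is a linear system of coordinates for the value $z_i(p)$. For each cyclic permutation $(i,j,k)$ of $(1,2,3)$, put
\[
q_k=x_{ij}+x_{ji},\qquad r_k=\eta_i\wedge\eta_j .
\]
The \emph{cover of the joint} is the generically finite cover of the space of decorations defined by three equations in three unknowns:
\begin{equation}\label{joint}
r_k=q_ku_k+u_iu_j,\qquad k=1,2,3.
\end{equation}
Fibre products of such covers are always taken over the generic point.

\begin{lemma}\label{irreducible}
Fix a general configuration in $\cals_\Gamma$ and general decorations on some of its lines, and let the other decorations vary. Take any set of joints, each containing a line with variable decoration. Then the fibre product of their covers is irreducible.
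\end{lemma}

\begin{proof}
Consider first a single joint, with $z_3$ variable. For general $z_1,z_2$, the functions $q_1,q_2,r_1,r_2$ are affine coordinates for $w_3$, and the solutions of (\ref{joint}) are freely parametrized by $q_1,q_2,u_1,u_2$. So the cover is irreducible.

The cover of a joint is pulled back from the space of values of the decorations at that joint. For two distinct joints these values are independent linear functions, so the two Galois closures have no common branch divisor in the affine space of variable decorations. The intersection of one Galois closure with the compositum of the others is thus unramified in codimension one over an affine space, hence trivial. So the Galois closures are linearly disjoint.
\end{proof}

Let $Z_\Gamma$ be the irreducible variety parametrizing a configuration in $\cals_\Gamma$, a decoration of each line, and a solution of (\ref{joint}) at each joint. Let $D_\Gamma$ be its quotient by the following operations, which together act generically freely:
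\begin{itemize}
\item translating $(\nu_i)_i$ by a tangent vector to $\cals_\Gamma$, which changes no $q_k$;
\item multiplying all $\nu$, $\iota$ and $u$ by one scalar;
\item changing the sign of one $\iota_i$, together with $u_j$ and $u_k$ at each joint on $\ell_i$.
\end{itemize}

The group $SL_2$ acts on $D_\Gamma$ through the values of the $\iota_i$. The group $PGL_4$ acts as well. To see this, regard $\nu_i$ as a section of the normal bundle $N_i$, and $\pm\iota_i$ as a pair of sections of $(\det N_i)^{1/2}$. In the tangent basis $t_i=(1,v_i)$ at the joint, $q_k$ is the $t_k$-component of $\nu_i-\nu_j$, and $\eta_i$ is $\iota_i$ in the frame $(t_j\wedge t_k)^{1/2}$. Rescaling the $t_i$ or changing the square roots preserves (\ref{joint}) when $u_k$ transforms like $r_k/q_k$. We set
\[
\overline D_\Gamma=D_\Gamma/(PGL_4\times SL_2).
\]
The group $PGL_4\times PGL_2$ acts generically freely on $D_\Gamma$, with orbits of dimension 18.

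\subsection{The divisors}

\begin{proposition}\label{valuation}
Let $\Gamma$ be an admissible pattern with $n$ edges, whose underlying graph has no nontrivial automorphism. Then $\cala(n)/O_n$ has an $SL_2$-invariant divisorial valuation $\ord_\Gamma$, with residue field $\C(D_\Gamma)$, centred at the diagonal data of the configurations in $\cals_\Gamma$. Its restriction to $\C(\calx(n))$ is $PGL_4$-invariant.
\end{proposition}

\begin{proof}
Start from a general configuration $(y_i)_i$ in $\cals_\Gamma$. Replace $y_i$ by $y_i+t\nu_i$ and put $I_i=t\iota_i$. Put $U_{ij}=tu_{ij}/p_{ij}$ if $\ell_i$ meets $\ell_j$, and $U_{ij}=t^2u_{ij}$ otherwise. By (\ref{expansion}), every $\mu_{ij}$ becomes divisible by $t^2$.

Suppose that $\ell_i$ meets $\ell_j$, so that $y^0_{ij}=-pv_{ij}$. The value of $p\mu_{ij}/t^2$ at $t=0$ is
\[
\iota_i(p)\wedge\iota_j(p)-u_{ij}\,(\nu_i(p)-\nu_j(p))\wedge v_{ij}-u_{ik}u_{kj}\,(v_i-v_k)\wedge(v_j-v_k),
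\]
where the last term occurs only if the two lines belong to a joint, with third line $\ell_k$. At a joint these are the equations (\ref{joint}), with $u_k=u_{ij}$ for cyclic $(i,j,k)$. If the two lines belong to no joint, the equation determines $u_{ij}$ rationally. If the lines are skew, the equation at $t=0$ expresses $u_{ij}$ in terms of the decorations and the unknowns of the meeting pairs.

Now blow up $\LL^{2n}$ along $\cals_\Gamma\times\{0\}$, and take $t$ to be a local equation of the exceptional divisor. This divisor parametrizes configurations with decorations, modulo translation and scaling. We have shown that the equations $\mu/t^2=0$ define a variety, \'etale over the blow-up, on which $\{t=0\}$ is an irreducible divisor $\widetilde D$, birational to $Z_\Gamma$ modulo translation and scaling. The \'etale locus includes the points with $\iota=0$, $u=0$ and $\nu$ general, and these extend to diagonal data of skew lines. So $\widetilde D$ is a divisor over the component of $\calf$ that corresponds to $\cala(n)$.

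Let $\ord_\Gamma$ be the induced valuation on $\cala(n)/O_n$. Its residue field is the fixed field of the stabilizer of $\widetilde D$ in $W\times W$. As $g=1$ on $\widetilde D$, this stabilizer is diagonal. Its underlying permutations preserve $\cals_\Gamma$, so they are trivial by Lemma \ref{grids}(i). The stabilizer is therefore the group of signs, and the residue field is $\C(D_\Gamma)$. Invariance under $SL_2$ is clear.

The equations of $\cals_\Gamma$ and the entries of $I$ and $U$ all vanish along $\widetilde D$, and the ratios of those vanishing to order one generate $\C(\widetilde D)$ over $\C(\cals_\Gamma)$. Thus our valuation comes from an exceptional divisor of the normalized blow-up of $\cala(n)$ along the $O_n$-saturation of $\cals_\Gamma$. By (\ref{bundle}), its restriction to $\C(\calx(n))$ comes from an exceptional divisor of the normalized blow-up of $\caln(n)$ along the $(GL_n\times Sp_{2n+2})$-saturation of $\cals_\Gamma$. This centre is $GL_4$-invariant: up to equivalence, a diagonal datum is a matrix whose rows take values in mutually orthogonal symplectic planes and vanish on the given lines. There are finitely many exceptional divisors, so the connected group $GL_4$ preserves each of them.
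\end{proof}

\begin{remark}\label{degree}
For $r=0$ and general $q$, the system (\ref{joint}) has five simple solutions: $u=0$, and four with $u_k^2=q_iq_j$. So if $\Gamma$ has $j$ joints, the main component of $\calf$ has degree at least $5^j$ over $\LL^{2n}$. This map is the restriction of a framed instanton to the planes $\zeta=0,\infty$, and for the patterns of Lemma \ref{count} below $j$ is of order $n^{3/2}$. Hence a general instanton of large charge is not determined by its restriction to two planes, contrary to what is asserted in \cite{HT}.
\end{remark}

\section{Rational curves on the boundary divisors}\label{rigidity}

This section proves the following result.

\begin{theorem}\label{nonuniruled}
There is an integer $s_1$ with the following property. If $\Gamma$ is obtained by adding layers to a full pattern with at least $s_1$ vertices of each colour, then $\overline D_\Gamma$ is not uniruled.
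\end{theorem}

\subsection{One joint}

The Jacobian matrix $\partial r/\partial u$ of (\ref{joint}) is symmetric, and its determinant is irreducible. At a general zero of the determinant, the kernel is spanned by a vector $h$ with $h_1h_2h_3\ne0$, and
\begin{equation}\label{kernel}
h_kq_k=-h_iu_j-h_ju_i,\qquad h_kr_k=\psi_k-\psi_i-\psi_j,\qquad\text{where }\psi_k=h_ku_iu_j .
\end{equation}
So this locus is parametrized by $u$ and $[h]$. The second derivative of $\sum h_kr_k$ in the direction $h$ is $6h_1h_2h_3\ne0$. Hence the cover has a simple fold there, over an irreducible hypersurface $\Sigma$ in the space $\C^{12}$ of the $(w_1,w_2,w_3)$. The tangent hyperplane to $\Sigma$ is
\begin{equation}\label{tangent}
\sum_kh_k(\dot r_k-u_k\dot q_k)=0 .
\end{equation}
The hypersurface $\Sigma$ is preserved by $\mathfrak{sl}_2$, acting on the three $\eta_i$ simultaneously, and by the vector fields
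\[
\tau_k=\partial_{x_{ij}}-\partial_{x_{ji}},\qquad
\sigma_k=2x_{ij}\partial_{x_{ij}}+2x_{ji}\partial_{x_{ji}}+\eta_i\partial_{\eta_i}+\eta_j\partial_{\eta_j}.
\]

\begin{lemma}\label{symmetries}
\begin{itemize}
\item[(i)] Let $(w_1,w_2)$ be general. A vector $(\dot w_1,\dot w_2,0)$ tangent to $\Sigma$ at all general points of $\Sigma$ above $(w_1,w_2)$ is a combination of $\tau_3$ and $\sigma_3$. In particular, it vanishes if $\dot w_1=0$ or $\dot w_2=0$.
\item[(ii)] Let $\xi=\xi_1+\xi_2+\xi_3$, where $\xi_i$ is an affine vector field in $w_i$. If $\xi$ is tangent to $\Sigma$, then it is a linear combination of the $\tau_k$, the $\sigma_k$ and an element of $\mathfrak{sl}_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Here $q_3$ and $r_3$ are fixed and nonzero. The points in question are parametrized by $u_1,u_2,h_1,h_2$, through $u_3=(r_3-u_1u_2)/q_3$ and (\ref{kernel}). Write $\dot\eta_1=m_1\eta_1+m_1'\eta_2$ and $\dot\eta_2=m_2\eta_2+m_2'\eta_1$. Then
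\[
\dot r_1=m_2r_1-m_2'r_2,\qquad\dot r_2=m_1r_2-m_1'r_1,\qquad\dot r_3=(m_1+m_2)r_3 .
\]
The only terms of (\ref{tangent}) with poles are $m_2'h_1r_2$, along $h_2=0$, and $m_1'h_2r_1$, along $h_1=0$. So $m_1'=m_2'=0$, and (\ref{tangent}) becomes
\[
(\dot q_3/q_3-2m_1)\psi_1+(\dot q_3/q_3-2m_2)\psi_2-\dot q_1h_1u_1-\dot q_2h_2u_2=0 .
\]
The four functions $\psi_1,\psi_2,h_1u_1,h_2u_2$ are linearly independent, and (i) follows.

(ii) If $\xi_3=0$, then $\xi$ is a combination of $\tau_3$ and $\sigma_3$ by (i). The coefficients are constant, since $\xi_1$ and $\xi_2$ depend on separate variables. We apply this remark to brackets, which are again tangent to $\Sigma$.

The bracket $[\tau_k,\xi]$ is constant and has no $k$-th component, so it is a multiple of $\tau_k$. After subtracting multiples of the $\sigma_k$, the coefficients of $\xi$ are thus independent of the $x_{ij}$. The same then holds for $[\sigma_k,\xi]$, which must again be a multiple of $\tau_k$. This excludes the terms of type $\eta\,\partial_x$ and $\partial_\eta$. After subtracting multiples of the $\tau_k$, we are left with $\dot x_{ij}=0$ and $\dot\eta_i=L_i\eta_i$.

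Subtracting an element of $\mathfrak{sl}_2$, we make $L_3$ scalar. The brackets of $\xi$ with $\mathfrak{sl}_2$ now have no third component and do not move the $x_{ij}$. So they vanish, and all $L_i$ are scalar. By (\ref{kernel}) the functions $h_kr_k$ are linearly independent. So (\ref{tangent}) gives $L_i+L_j=0$ for all $i\ne j$, whence $\xi=0$.
\end{proof}

\subsection{One layer}

\begin{proposition}\label{layer}
If $\Gamma^+$ is obtained from an admissible pattern $\Gamma$ by adding a layer, then the general fibre of $D_{\Gamma^+}\to D_\Gamma$ is irreducible and of general type.
\end{proposition}

\begin{proof}
Let the new vertex be $a$, joined to the sets $\sB$ and $\sC$. Moving $a$ displaces each new line by an element $\varphi$ of $\LL$. The two coefficients of $\varphi$ are independent, because the line moves in a ruling of a smooth quadric. Let $M$ be the variety of positions of $a$ and decorations of the new lines, modulo simultaneous translation by $\varphi$. By Lemma \ref{grids}(ii), our fibre is the fibre product over $M$ of the covers of the joints $abc$, $(b,c)\in\sB\times\sC$, divided by the signs of the new lines. It is irreducible by Lemma \ref{irreducible}.

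At the joint $abc$, number the lines $ab,ac,bc$ as $1,2,3$. The decoration of the old line $bc$ is a free parameter, which enters this cover and no other. Fix a general point $o\in M$. A \emph{conormal} of the joint is the conormal at $o$ to its branch divisor, for a decoration of $bc$ that is general among those placing $o$ over $\Sigma$.

\medskip\noindent
\emph{Claim 1.} Let $\sB'\subset\sB$ and $\sC'\subset\sC$ have nine elements each. If a tangent vector at $o$ is killed by all conormals of the joints in $\sB'\times\sC'$, then modulo $\varphi$ it moves neither $a$ nor the decorations of the corresponding eighteen lines.

\medskip
The position $p$ of the joint varies with $a$. Changing the slope of the decoration of $bc$, while keeping its value at $p$, therefore adds an arbitrary multiple of $da$ to the conormal. So $\dot a=0$.

By Lemma \ref{symmetries}(i), at each joint the vector has the form $\alpha\tau_3+\lambda\sigma_3$. On each of the eighteen lines, $\dot\iota$ is then proportional to $\iota$ at nine points, so it is a multiple of $\iota$. Hence $\lambda$ is the same at all 81 joints. In the same way, $\dot x_{13}=\dot x_{23}=0$ says that $\dot\nu$ is proportional to $\varphi$ at nine points of each line, so it is a multiple of $\varphi$ on each line.

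Finally, $\dot q_3=2\lambda q_3$ at the 81 joints. The left-hand side lies in a subspace of $\C^{81}$ of dimension at most 18 that depends only on the configuration. The vector of the $q_3$ is a general element of a subspace of dimension at least 27, since each line $ab$ contributes the values of an arbitrary quadratic polynomial, up to fixed nonzero factors. So $\lambda=0$, and $\dot q_3=0$ says that the eighteen multiples of $\varphi$ are equal.

\medskip\noindent
\emph{Claim 2.} There are five disjoint sets of joints such that general conormals, one for each joint, form five bases of $T_o^*M$.

\medskip
Restricted to the decoration $z$ of one new line, the conormals of a joint span the dual of $z(p)$, by Lemma \ref{symmetries}(i). A nonzero decoration vanishes at one point at most. Choosing conormals one at a time, we see that general conormals at any nine joints of the line span the dual of its 8-dimensional space of decorations.

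Split $\sB$ and $\sC$ into parts $\sB_i$ and $\sC_i$, $i\in\mathbb Z/10$, each with at least 100 elements. The five sets
\[
T_j=\bigcup_i\sB_i\times(\sC_{i+2j}\cup\sC_{i+2j+1}),\qquad0\le j\le4,
\]
are disjoint. Each consists of twenty blocks, which link the twenty parts in a cycle. It suffices to show that general conormals of $T_j$ have no common kernel.

Leave out one block. By the previous observation, a vector killed by the remaining conormals vanishes once it vanishes on $a$ and on nine lines of one part. So their common kernel has dimension at most 73. Now add the joints of the missing block one by one. The kernel decreases at most 73 times. At any other step a general conormal of the new joint, and hence every one, vanishes on the kernel. So all conormals of some $9\times9$ sub-block vanish on the final kernel, which is then zero by Claim 1.

\medskip
Keep only the joints of these five bases. It is enough to show that the product of their covers, modulo signs, is of general type. Start from the parameters provided by Claim 2 and move them along a general line, with coordinate $\epsilon^2$. Near $o$ the $k$-th cover has a fold
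\[
\upsilon_k^2=l_k(m)+c_k\epsilon^2+\cdots,
\]
where $m$ denotes local coordinates on $M$, the $l_k$ are the chosen conormals, and the $c_k$ are general constants. The signs act freely near $o$. Substitute $\epsilon^2m$ for $m$ and $\epsilon\upsilon_k$ for $\upsilon_k$. We obtain a model of the family whose fibre at $\epsilon=0$ has a component birational to
\[
K=\{\upsilon_k^2=l_k(m)+c_k\ \text{ for all }k\}.
\]
The plurigenera of a component of a special fibre are at most those of the general fibre \cite{Ta}. So it remains to prove that $K$ is of general type.

As the $c_k$ are general, there is $\delta>0$ such that, at every point $m$, the $l_k$ with $|l_k(m)+c_k|<\delta$ are linearly independent. The integral of $\prod|l_k+c_k|^{-1}$ over a ball of small fixed radius around $m$ is therefore at most a constant times $\prod(1+|l_k(m)|)^{-1}$. For a single basis, the function $(1+|m|)^2\prod(1+|l_k(m)|)^{-5}$ is integrable. H\"older's inequality, applied to the five bases, now shows that the forms $P(m)\,dm/\prod\upsilon_k$ with $\deg P\le1$ are square integrable. They thus extend holomorphically to a smooth projective model of $K$. Their ratios include the coordinates $m$, so $K$ is of general type.
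\end{proof}

\subsection{Large grids}

Let $\calv\to\calu$ be a family whose general fibre is irreducible, of positive dimension and of general type. The $N$-pointed birational moduli map $m_N$ is a rational map on the fibered power $\calv^N_\calu$. It identifies two pointed fibres when a birational map carries one to the other. Abramovich's theorem \cite[Theorem 0.1]{Ab} states that the image of $m_N$ is of general type for $N\gg0$.

Call a tangent vector at a general point of $\calv$ \emph{horizontal} if it is killed by $dm_1$. We need three consequences.
\begin{itemize}
\item[(H1)] A horizontal vector at a given point is determined by its image in $\calu$, since the fibres have finite birational automorphism groups.
\item[(H2)] Over a small disc through a very general point of $\calu$ that is contracted by $m_0$, the family of canonical models is trivial. The horizontal curves over the disc are the constant sections.
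\item[(H3)] Let $N\gg0$. On a variety dominating $\calv^N_\calu$, the tangent vectors to a general MRC fibre project to horizontal vectors on each factor.
\end{itemize}

We also use the main theorem of Deopurkar, Duryev and Patel \cite{DDP}. Let $X$ be a nondegenerate normal projective variety whose dual is a hypersurface. Then the map that sends a linear projection $X\to\PP^{\dim X}$, taken up to automorphisms of the target, to its ramification divisor is generically finite. This applies to the Segre threefold $(\PP^1)^3$, whose dual is defined by Cayley's hyperdeterminant.

\begin{proof}[Proof of Theorem \ref{nonuniruled}]
By Proposition \ref{layer}, the general fibre of $\overline D_{\Gamma^+}\to\overline D_\Gamma$ is of general type. So adding a layer preserves non-uniruledness, and we may assume that $\Gamma$ is full and very large. Let $F$ be the MRC fibre through a very general point of $D_\Gamma$, and $TF$ its tangent space there. It contains the tangent space to the orbit of $PGL_4\times SL_2$. We must show that the two are equal.

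Fix a full subpattern $\Gamma_1$ with $s_0$ vertices of each colour, and call the vertices outside it \emph{new}. Write $\Gamma_1+a$, $\Gamma_1+a+b$, and so on, for the full patterns obtained by adding new vertices, and put $\Gamma_2=\Gamma_1+a+b+c$. Call a tangent vector to $D_{\Gamma_2}$ \emph{flat} if its image is horizontal for each map $D_{\Gamma''}\to D_{\Gamma'}$, where $\Gamma_1\subset\Gamma'\subset\Gamma''\subset\Gamma_2$ are full and differ by one vertex. By (H1), a tangent vector to $D_{\Gamma_1}$ has at most one flat lift at a given point. Let $\calg$ be the distribution on $D_{\Gamma_1}$ formed by the vectors that have a flat lift at every general point above their base point.

\medskip\noindent
\emph{Claim 1.} The image of $TF$ in each $D_{\Gamma_2}$ consists of flat vectors. The map $TF\to TD_{\Gamma_1}$ is injective, with image in $\calg$.

\medskip
Adding $N$ vertices of one colour to $\Gamma'$ produces the $N$-th fibered power of $D_{\Gamma''}\to D_{\Gamma'}$. So flatness follows from (H3). Injectivity follows from (H1), as the patterns $\Gamma_2$ cover $\Gamma$. Finally, the fibre of $\calg$ is the intersection of an irreducible family of linear subspaces, so it is already the intersection of $\dim D_{\Gamma_1}+1$ general members. These are provided by disjoint triples of new vertices of $\Gamma$.

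\medskip
Fix $\xi\in TF$. By Claim 1, its image in $TD_{\Gamma_1}$ has a flat lift for all general choices of three new layers. Represent this image by a variation of $f$ and of the vertices and decorations of $\Gamma_1$. Extend the representative to $\Gamma_1+a$, to $\Gamma_1+b$ and to $\Gamma_1+c$ separately. This determines it on $\Gamma_2$, and by (H1) the result is \emph{local} in the following sense. The variation $\dot a$ depends only on the data of $\Gamma_1+a$, the variation of the decoration of $ab$ depends only on the data of $\Gamma_1+a+b$, and similarly for the other colours.

Number the lines $ab,ac,bc$ as $1,2,3$. With all other data fixed, the variation of $z_i$ is thus a branch $\xi_i(z_i)$ of an algebraic vector field on $\LL^2$.

\medskip\noindent
\emph{Claim 2.} The induced variation of $(w_1,w_2,w_3)$ at the joint $abc$ is tangent to $\Sigma$ at its general points.

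\medskip
Extend the image of $\xi$ to a local holomorphic section of $\calg$. Lift it flatly to $D_{\Gamma_1+b+c}$, and take an integral disc through a very general point above our base point. By (H2), the integral curves over this disc of the flat lift to $D_{\Gamma_2}$ are constant sections. In particular, the general one is single valued over the disc.

By locality, the flat lift is pulled back from the variety obtained by omitting the cover of the joint $abc$. There it is holomorphic at the general points lying over $\Sigma$, because each $z_i$ is general at such a point. If it were transversal to $\Sigma$, an open set of its integral curves would cross $\Sigma$ transversally. Their lifts through the fold would have a square root branch point over the disc, a contradiction.

\medskip\noindent
\emph{Claim 3.} The variation of $z_i(p)$ is an affine function of $z_i(p)$, whose linear part is independent of $p$ up to adding a scalar. After a reparametrization of $(\PP^1)^3$, we have $\dot a=\dot b=\dot c=0$ for all general new vertices.

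\medskip
Write $z_1=z^0+\zeta z^1$ and $\xi_1=\xi^0+\zeta\xi^1$. The variation of $z_1(p)$ is $\xi^0+p\xi^1+\dot pz^1$, where $\dot p$ does not depend on $z_1,z_2,z_3$. By Claim 2 and Lemma \ref{symmetries}(i), it does not change when $z_1$ varies with $z_1(p)$ fixed. Denoting by $\partial_0,\partial_1$ the derivatives in $z^0,z^1$, this reads
\[
\partial_1\xi^0+p\,(\partial_1\xi^1-\partial_0\xi^0)-p^2\,\partial_0\xi^1=-\dot p\cdot\mathrm{Id}.
\]
The field $\xi_1$ does not depend on the layer of $c$. Using three positions of $c$, we see that the three matrix coefficients on the left are scalars independent of $z_1$. So $\partial_0\xi^0$ does not depend on $z^1$, $\partial_1\xi^1$ does not depend on $z^0$, and their difference is constant. Hence $\xi_1$ is affine, and the linear part of the variation of $z_1(p)$ is $\partial_0\xi^0$ plus the scalar $p\,\partial_0\xi^1$.

The same identity shows that $\dot p$ is a polynomial of degree at most two in $p$. As $p$ is a M\"obius function of $c$, the variation $\dot c$ is the value at $c$ of a global vector field on $\PP^1$. The same holds for $\dot a$ and $\dot b$, and we absorb these three fields into $\dot f$.

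\medskip\noindent
\emph{Claim 4.} With this normalization, $\dot f\in\mathfrak{gl}_4\cdot f$.

\medskip
By Claims 2 and 3, Lemma \ref{symmetries}(ii) applies at the joint $abc$. So $\dot x_{12}$ is a multiple of $x_{12}$ plus a constant, and likewise for $x_{13}$. The kernels of $x_{12}$ and $x_{13}$ are the directions $[v_2-v_1]$ and $[v_3-v_1]$. As $c$ varies, they define two isomorphisms $\theta_2,\theta_3:\PP^1\to\PP(\C^2)$, given by the tangent planes of the two quadrics through the line $ab$. By Claim 3, $\theta_2$ and $\theta_3$ are moved by the same infinitesimal automorphism of $\PP(\C^2)$. Hence $\theta_2^{-1}\theta_3$ is stationary, and so is its fixed scheme.

This fixed scheme is the intersection of $\{a\}\times\{b\}\times\PP^1$ with the ramification divisor of $f$. If $R$ is the equation of that divisor, then $\dot R/R$ is constant along general lines in all three directions, hence constant. The claim follows from \cite{DDP}, since $f$ is general.

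\medskip
Now choose a second full subpattern $\Gamma_1'\subset\Gamma$, of the same size as $\Gamma_1$ and disjoint from it. By Claims 3 and 4, after subtracting from $\xi$ an element of $\mathfrak{pgl}_4$ we may assume that the lines of $\Gamma'_1$ do not move. Then $\dot p=0$, and on each of these lines $\xi_i(z)=L_iz+\text{constant}$, with $L_i$ acting on the values of $z$.

By Lemma \ref{symmetries}(ii), $L_i$ acts separately on $\nu$ and $\iota$. On $\nu$ it has an eigenvector in each of the many directions $[v_j-v_i]$, so it is a scalar there. At each joint the coefficients of $\sigma_1,\sigma_2,\sigma_3$ are therefore equal. It follows that the three $L_i$ coincide, and equal a scalar plus an element of $\mathfrak{sl}_2$ acting on $\iota$. So all the $L_i$ on $\Gamma'_1$ coincide.

The constant terms are combinations of the $\tau_k$ at every joint. Thus they do not move the $\iota_i$, and they move the $\nu_i$ by a deformation preserving all incidences, which is tangent to $\cals_{\Gamma'_1}$ by Lemma \ref{grids}(iii). We conclude that the image of $\xi$ in $TD_{\Gamma_1'}$ comes from $\mathfrak{sl}_2$. By Claim 1 applied to $\Gamma'_1$, so does $\xi$.
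\end{proof}

\section{Rational curves on the moduli space}\label{moduli}

\begin{lemma}\label{count}
There is $\varepsilon_0>0$ such that, for every large $n$, at least $2^{\varepsilon_0n}$ pairwise non-isomorphic graphs with $n$ edges and no nontrivial automorphism underlie patterns as in Theorem \ref{nonuniruled}.
\end{lemma}

\begin{proof}
Let $k$ be the largest multiple of 16 with $(3+\frac{11}{64})k^2\le n$. The sums of $k/8$ distinct integers between $5k/4$ and $3k/2$ fill an interval of length at least $k^2/64$ centred at $11k^2/64$. So $n-3k^2$ is such a sum. Start from the full pattern with $k$ vertices of each colour, and add $k/8$ vertices having these integers as degrees, half of colour $a$ and half of colour $b$. Join each of them to a random subset, of the required size, of the $2k$ original vertices of the other two colours. For large $k$, each step adds a layer.

The original vertices have degree at least $2k$, so an automorphism fixes each added vertex. For two given original vertices, there are $k/16$ added vertices each of which is adjacent to exactly one of them with probability at least $1/4$, independently. So with probability tending to one there is no nontrivial automorphism. There are at least $\binom{2k}{k/2}^{k/8}\ge2^{k^2/8}$ choices, and each isomorphism class occurs at most $(3k)!$ times.
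\end{proof}

Let $\PP=|\calo_\GG(n)|$, and let $Y$ be a smooth projective model of $\calx(n)/PGL_4$.

\begin{proposition}\label{descent}
Let $\Gamma$ be one of the patterns of Lemma \ref{count}. The jumping divisor of a general configuration in $\cals_\Gamma$ is a stable point of $\PP$, with trivial stabilizer in $PGL_4$. The restriction of $\ord_\Gamma$ to $\C(Y)$ is divisorial, with residue field $\C(\overline D_\Gamma)$.
\end{proposition}

\begin{proof}
Hilbert--Mumford weights are additive on products. So the first assertion on stability is Mumford's criterion for a tuple of lines \cite[Proposition 4.3]{GIT}: fewer than $n/2$ of them pass through a point or lie in a plane, and for each line $\ell$ of $\PP^3$, more of them are skew to $\ell$ than equal to it. The first two conditions are clear. For the third, consider the quadric of a vertex. If $\ell$ lies on it, then $\ell$ is skew to all other lines of one ruling. Otherwise $\ell$ meets at most two lines of each ruling. An element of the stabilizer fixes every line, by Lemma \ref{grids}(i). It then fixes every joint, so it is trivial.

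We use the following fact. Let a connected reductive group $G$ act birationally on a variety, preserving a divisorial valuation. Suppose that an equivariant rational map to a projectivized representation sends the generic point of the divisor to a stable point. Then the valuation restricts to a divisorial valuation of the field of invariants, whose residue field is the field of $G$-invariants of the original residue field. Indeed, choose a normal projective equivariant model on which the valuation is a divisor and the map is a morphism. The preimage of the stable locus has a geometric quotient \cite[Proposition 2.18]{GIT}, in which the image of the divisor is its own geometric quotient.

Apply this first to $SL_2$ and the covariant $\sum I_i\otimes I_i\in S^2\LL$. On the divisor its projective class is that of $\sum\iota_i\otimes\iota_i$, which is general and hence stable. Then apply it to $SL_4$ and $\Delta_\beta$, using Proposition \ref{valuation}. The resulting residue field is that of the quotient of $D_\Gamma/SL_2$ by an action with rationally connected orbits of dimension 15. As $\overline D_\Gamma$ is not uniruled, these orbits are the fibres of the map to $\overline D_\Gamma$.
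\end{proof}

Stable points with trivial stabilizer form an open set $\PP^\circ$, on which the quotient map is a principal bundle. So $\Delta_\beta\in\PP^\circ$ for general $\beta$, and $\dim Y=8n-18$. We choose $Y$ so that:
\begin{itemize}
\item the valuations of Proposition \ref{descent} are divisors $E_\Gamma\subset Y$;
\item the map $Y\to\PP/\!/SL_4$ is a morphism;
\item the map sending a general point to the Chow form of the orbit closure of $\Delta_\beta$ is a morphism.
\end{itemize}
Let $H$ be the nef divisor class given by the last map. If a curve $\gamma$ passes through a general point of $Y$, then $H\cdot\gamma$ is the degree of the 16-dimensional cycle swept out in $\PP$ by the orbits over $\gamma$. Suppose that, on a finite cover $\gamma'$ of $\gamma$, these orbits are represented by a map $\gamma'\to\PP$ of degree $h$. Since $GL_4$ acts on $\PP$ by forms of degree $2n$, B\'ezout's inequality on $\PP^{15}\times\gamma'$ gives
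\begin{equation}\label{upper}
H\cdot\gamma\le16\,(2n)^{15}\,h .
\end{equation}

\begin{proposition}\label{lower}
Every rational curve $\gamma$ through a very general point of $Y$ satisfies $H\cdot\gamma\ge2^{\varepsilon_0n}/(n+1)$.
\end{proposition}

\begin{proof}
The curve is free. We first show that $E_\Gamma\cdot\gamma>0$. Choose a family of deformations of $\gamma$ that is generically finite and dominant over $Y$, and complete it to a proper family whose fibres are connected unions of rational curves. Some divisor in the total space dominates $E_\Gamma$. If $E_\Gamma\cdot\gamma=0$, this divisor misses the general fibre, so it is a union of components of fibres. Then $E_\Gamma$ is uniruled, contrary to Theorem \ref{nonuniruled}.

A general deformation of a free curve avoids any given subset of codimension two. So we may assume that $\gamma$ meets every $E_\Gamma$ at a general point. The orbits over $\gamma$ sweep out an irreducible variety $T\subset\PP$ of dimension 16 and degree at most $H\cdot\gamma$. For each $\Gamma$ it contains the 15-dimensional orbit of the jumping divisor of a configuration in $\cals_\Gamma$, and these orbits are distinct by Lemma \ref{grids}(i).

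Products of linear forms of degree $n$ are cut out by Brill's equations, which have degree $n+1$ \cite[Chapter 4, Theorem 2.12]{GKZ}. By Lemma \ref{general}(ii), there is thus a hypersurface of degree $n+1$ in $\PP$ that contains all these orbits but not $T$. Their closures are components of its intersection with $T$, so there are at most $(n+1)\deg T$ of them.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm2}]
Part (i) follows from Theorem \ref{nonuniruled}, Lemma \ref{count} and Proposition \ref{descent}. Part (ii) follows from Proposition \ref{lower} and (\ref{upper}), for any $\varepsilon<\varepsilon_0$. For (iii), restrict the family to a very general line in the parameter space. This gives a curve of degree at most $2nd$, to which the same estimate applies.
\end{proof}

\section{The variety of ADHM data is not unirational}\label{final}

From now on $n$ is large and even. Put $k=n/2-4$. For general $\beta$, let $V_\beta$ be the double cover of $\GG$ branched along $\Delta_\beta=0$. Its points are the pairs $(\lambda,s)$, with $\lambda$ a nonzero Pl\"ucker vector and $s^2=\Delta_\beta(\lambda)$, modulo $(\lambda,s)\sim(t\lambda,t^{n/2}s)$. By Lemma \ref{general}(i), $V_\beta$ is klt; being Gorenstein, it has canonical singularities. Its canonical bundle is the pull-back of $\calo_\GG(k)$. So $V_\beta$ is of general type, and its canonical forms are identified with $H^0(\GG,\calo(k))$.

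The group $G=GL_n\times Sp_{2n+2}\times GL_4$ acts on the family of the $V_\beta$ over $\caln(n)$, with $GL_n$ acting on $s$ through the determinant. Let $\widehat Y$ be a smooth projective model of the quotient, with a morphism $\pi:\widehat Y\to Y$.

\begin{lemma}\label{dominates}
The general fibre of $\pi$ is birational to $V_\beta$, and $\cala(n)$ dominates $\widehat Y$.
\end{lemma}

\begin{proof}
Let an element of $G$ fix a general $\beta$. As $\Delta_\beta\in\PP^\circ$, its $GL_4$ component is a scalar $t$. By Lemma \ref{general}(iii), its $GL_n$ component is then $\pm t$. It sends $(\lambda,s)$ to $(t^2\lambda,(\pm t)^ns)$, which is the same point of $V_\beta$ because $n$ is even. This proves the first assertion.

An ADHM datum $\beta$ comes with the point $(e_2\wedge e_3,1)$ of $V_\beta$. By (\ref{bundle}), a general triple $(\beta,\lambda,s)$ is $G$-equivalent to one with $\beta\in\cala(n)$ and $\lambda=e_2\wedge e_3$. Then $s=\pm1$, and a reflection in $O_n$ changes the sign.
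\end{proof}

It remains to prove that $\widehat Y$, which has dimension $8n-14$, is not uniruled. The point is that a free section can exist in a family of varieties of general type only if the family varies little.

\begin{proposition}\label{height}
There is an absolute constant $C$ with the following property. Let $\widehat\gamma:\PP^1\to\widehat Y$ be a nonconstant map through a very general point, let $\gamma=\pi\circ\widehat\gamma$, and let $\kappa=-K_Y\cdot\gamma$. Then $\kappa>0$ and $H\cdot\gamma\le n^C\kappa$.
\end{proposition}

\begin{proof}
The map $\gamma$ is nonconstant, since the fibres of $\pi$ are of general type. Both curves are free, so $\kappa\ge2$. Call a quantity \emph{small} if it is at most $\kappa$ times a fixed power of $n$. The \emph{slopes} of a vector bundle on $\PP^1$ are the degrees of its line summands.

\medskip\noindent
\emph{Claim 1.} The family $\widehat Y\times_Y\PP^1\to\PP^1$ has a smooth projective model $\varpi:\calw\to\PP^1$ in which the normal bundle $N$ of the section given by $\widehat\gamma$ has slopes at least $-\kappa$.

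\medskip
Let $N_0$ be the kernel of $\widehat\gamma^*T_{\widehat Y}\to\gamma^*T_Y$, and let $\delta$ be the length of the cokernel. The image has degree $\kappa-\delta$. Every quotient of $\widehat\gamma^*T_{\widehat Y}$ has nonnegative degree, so the slopes of $N_0$ are at least $\delta-\kappa$.

The number $\delta$ is also the length of the torsion of the relative differentials along the section, that is, N\'eron's defect of smoothness. Blowing up a point of the section at which the family is not smooth lowers the defect \cite[\S3.3, Proposition 5]{BLR}, and twists the relative tangent bundle along the section by $\calo(-1)$. After at most $\delta$ such steps the family is smooth along the section. We then resolve the singularities away from the section.

\medskip\noindent
\emph{Claim 2.} The slopes of $\cale_m=\varpi_*\omega^m_{\calw/\PP^1}$ are at most $2mn\kappa$.

\medskip
Let $K=\C(\PP^1)$. Over $\overline K$, the generic fibre is birational to some $V_\beta$, and the section is a point above a line $\ell$ with $\Delta_\beta(\ell)\ne0$. The norm of an $m$-canonical form is a section of $\calo_\GG(2mk)$, so a nonzero form vanishes at this point to order at most $4mk$. Filter $\cale_m$ by the order $j$ of vanishing along the section. The $j$-th graded piece embeds in $S^jN^\vee\otimes(\det N^\vee)^m$. By Claim 1 its slopes are at most $(j+4m)\kappa\le2mn\kappa$.

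\medskip
By Fujita's theorem \cite{Fu}, the slopes of $\cale_1$ are nonnegative. Its rank is at most $n^4$. By the proof of Claim 2, its quotient by any step of the filtration has degree at most $2n^5\kappa$. So every step has slopes at least $-2n^5\kappa$.

We use the last two steps. Let $\tau$ be the equation of the tangent hyperplane to $\GG$ at $\ell$. The sections of $\calo_\GG(k)$ vanishing at $\ell$ to order $2k$ are the multiples of $\tau^k$. Those vanishing to order at least $2k-1$ are the products of $\tau^{k-1}$ with the five-dimensional space of linear forms vanishing at $\ell$. We can therefore choose a generator $\omega_0$ of the first space, and complete it to a basis $\omega_0,\dots,\omega_4$ of the second, by sections of $\cale_1$ having only a pole of small order at $\infty\in\PP^1$.

The ratios $x_i=\omega_i/\omega_0$ are affine coordinates on $\GG\setminus\{\tau=0\}\simeq\mathbb A^4$. In these coordinates
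\[
\omega_0=\frac{dx_1\wedge\dots\wedge dx_4}{\sqrt{P(x)}},
\]
where $P$ is a polynomial of degree $2n$ proportional to $\Delta_\beta/\tau^n$.

\medskip\noindent
\emph{Claim 3.} The coefficients of $P$ lie in $K$ and have small degree.

\medskip
The Wronskian $\Omega=\omega_0^5\,dx_1\wedge\dots\wedge dx_4$ is a section of $\cale_6$ with only a pole of small order at $\infty$. We have
\[
\Omega^2\,\omega_0^{2n-12}=\omega_0^{2n}\,P(x).
\]
This expresses the left-hand side as a linear combination of the monomials of degree $2n$ in $\omega_0,\dots,\omega_4$, which are linearly independent. All these terms are sections of $\cale_{2n}$ with only a pole of small order at $\infty$. By Claim 2, in a splitting of $\cale_{2n}$ they are vectors of polynomials of small degree. There are only $\binom{2n+4}4$ monomials, so the claim follows from Cramer's rule.

\medskip
As $\Delta_\beta(\ell)\ne0$, the top-degree part of $P$ is proportional to $Q^n$, where $Q$ is the nondegenerate quadratic form whose null lines are the lines of $\GG$. By Gauss's lemma, we can take $Q$ with coefficients of small degree. Diagonalize $Q$ and adjoin four square roots to bring it to standard form. The new coordinates differ from a standard chart of $\GG$ by a similarity. After a reflection if necessary, this similarity comes from $PGL_4$. So, on a cover of $\PP^1$ of degree at most 16, the orbits over $\gamma$ are represented by a map to $\PP$ of small degree. By (\ref{upper}), $H\cdot\gamma$ is small.
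\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm1}]
Suppose that $\widehat Y$ is uniruled, and take $\gamma$ as in Proposition \ref{height}. By the theorem of Miyaoka and Mori \cite{MM}, \cite[II.5.8]{Ko}, through each point of $\gamma$ there is a rational curve $\gamma_1$ with
\[
H\cdot\gamma_1\le2\dim Y\cdot\frac{H\cdot\gamma}{-K_Y\cdot\gamma}\le16\,n^{C+1}.
\]
As $\gamma$ passes through a very general point of $Y$, this contradicts Proposition \ref{lower} for large $n$. So $\widehat Y$ is not uniruled, and by Lemma \ref{dominates} the variety $\cala(n)$ is not rationally connected.

Finally, suppose that a rational family of ADHM data dominates $\calx(n)$. Its saturation under the rational group $SO_n\times SL_2$ has the same dimension as $\cala(n)$, which would make $\cala(n)$ unirational. Hence there is no such family.
\end{proof}

\end{document}
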